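\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Skew-shift operators at arbitrary coupling]{Skew-shift Schr\"odinger operators at arbitrary coupling: positive Lyapunov exponents on part of the spectrum, and spectral intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators generated by the skew-shift on $\T^d$ and a non-constant trigonometric polynomial, with no assumption on the coupling. We show that the Lyapunov exponent is positive on a subset of the spectrum of positive Lebesgue measure. This holds for almost every frequency if $d=2$, and for every irrational frequency if $d\geq3$. For $d\geq 3$ the spectrum also contains an interval. Thus the weak coupling behavior of the almost Mathieu operator, namely zero exponent on a Cantor spectrum, does not persist for these models. The proof expands the eigenvalue counting function in signs of Schur complements, which are controlled through the number of their zeros and poles in the phase.
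\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq2$, $\omega\in\T=\R/\Z$ and $a=(a_0,\dots,a_{d-1})\in\T^d$. The operators studied here are
\begin{equation}\label{model}
H(a)=\Delta+v(p_a(n))\delta_{n,n'}\ \text{ on }\ell^2(\Z),\qquad
p_a(n)=\sum_{i=0}^{d-1}\binom ni a_i+\binom nd\omega,
\end{equation}
where $(\Delta\psi)(n)=\psi(n+1)+\psi(n-1)$ and $v:\T\to\R$. One has $p_a(n+1)=p_{Ta}(n)$ for the skew-shift
$$Ta=(a_0+a_1,\ \dots,\ a_{d-2}+a_{d-1},\ a_{d-1}+\omega).$$
For irrational $\omega$ this map is minimal and uniquely ergodic, so the spectrum $\Sigma$ does not depend on $a$. The Lyapunov exponent is
$$L(E)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A_n(E;a)\|\,da,$$
where
$$A_n(E;a)=A(T^na)\cdots A(Ta),\qquad A(a)=\begin{pmatrix}E-v(a_0)&-1\\1&0\end{pmatrix}.$$
The basic example is $v(y)=2\lambda\cos2\pi y$ with $d=2$.

For $d=1$ this example would be the almost Mathieu operator. When $0<|\lambda|\leq1$ its Lyapunov exponent vanishes on the spectrum \cite{BJ02}, and for all $\lambda\neq0$ the spectrum is a Cantor set \cite{AJ09}. Cantor spectrum is now known for all analytic one-frequency potentials in the regime of positive exponent \cite{GJY26,HSY26}. A weak i.i.d.\ potential with values filling an interval behaves in the opposite way: $L$ is positive everywhere and the spectrum is an interval. The skew-shift has zero entropy, but it is expected to be on the random side as soon as $d\geq2$.

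At large coupling much of this has been confirmed. Herman's argument \cite{Her83} gives $L\geq\log|\lambda|$ for the cosine. For large analytic potentials and $d=2$, Bourgain-Goldstein-Schlag \cite{BGS01} proved large deviation estimates, positivity of $L$, and localization for most parameters; see \cite{WPP26} for a recent multi-frequency version of the first two results. Kr\"uger \cite{Kru12} showed that for $d=2$, Diophantine $\omega$ and large coupling the spectrum contains intervals. Some regularity of the potential is needed here, since a generic continuous sampling function on $\T^d$ gives Cantor spectrum \cite{ABD09}.

Far less is known at weak coupling. For $d=2$, Bourgain \cite{Bou00b,Bou02} obtained positive exponents on part of the spectrum, and some point spectrum, for special frequencies. These form a set of positive but small measure that depends on the coupling. Kr\"uger \cite{Kru11} proved positivity for most energies when $d$ is large depending on the coupling. Han-Lemm-Schlag \cite{HLS20a} gave a finite-size criterion for positivity, and in \cite{HLS20b} they related low order perturbation theory to Weyl sums.

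\subsection{Bourgain's conjectures}

For the cosine model and every $\lambda\neq0$, it is conjectured (see \cite[Chapter 15]{Bou05}, and also \cite{Kru12,HLS20a}) that
\begin{itemize}
\item[(1)] the Lyapunov exponent is positive at all energies;
\item[(2)] the spectrum has no gaps.
\end{itemize}
To our knowledge, for fixed $d$, a typical frequency and small $\lambda$, even the opposite extremes had not been excluded. That is, the following questions were open.
\begin{itemize}
\item[(Q1)] Can $L$ vanish identically on the spectrum?
\item[(Q2)] Can the spectrum be a Cantor set?
\end{itemize}
We answer (Q1) in the negative for $d=2$ and almost every frequency. We answer both questions in the negative for all $d\geq3$ and all irrational frequencies. The full conjectures (1) and (2) are not proved here.

\subsection{Main results}

Throughout, $v$ is a non-constant real trigonometric polynomial of degree $q$. The coupling is absorbed in $v$ and is arbitrary.

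\subsubsection{Quantitative estimates for the counting function}

For a finite interval $\Lambda\subset\Z$, let $N_\Lambda(E;a)$ be the number of eigenvalues of the Dirichlet restriction $H_\Lambda(a)$ that are smaller than $E$. Write $e(t)=e^{2\pi it}$ and $B_J=\{1,\dots,2^J-1\}$. For an integer $l\geq1$, we correlate the counting function with a Weyl sum:
\begin{equation}\label{FJ}
F_{l,J}(E)=2^{-J}\int_{\T^d}N_{B_J}(E;a)\sum_{k\in B_J}e(-lp_a(k))\,da .
\end{equation}
This function vanishes outside $[-M,M]$, where $M=2+\max|v|$. Put
$$\|f\|_*=\sup_{E}|f(E)|\quad(d\geq3,\ \omega\text{ fixed}),\qquad
\|f\|_*=\sup_E\Big(\int_\T|f(\omega,E)|^2d\omega\Big)^{1/2}\quad(d=2).$$

\begin{thm}\label{conv}
For each $l\geq1$ there is a function $F_l$ such that
$$\|F_{l,J}-F_l\|_*\leq C\sqrt q\,2^{-J/120}\quad\text{for all }J\geq2,$$
where $C$ is an absolute constant. If $d\geq3$, then $F_l$ is continuous in $E$.
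\end{thm}

We call $\omega$ \emph{admissible} for $v$ if it is irrational and, for every $l\geq1$, the sequence $F_{l,J}$ converges in $L^2(\R,dE)$. If $d\geq3$, every irrational $\omega$ is admissible. If $d=2$, Theorem \ref{conv} gives
$$\int_\T\sum_J\|F_{l,J+1}-F_{l,J}\|_{L^2(dE)}\,d\omega<\infty,$$
so almost every $\omega$ is admissible.

\subsubsection{Positive Lyapunov exponents and intervals in the spectrum}

\begin{thm}\label{pos}
If $\omega$ is admissible, then
$$\mes\{E\in\Sigma:\ L(E)>0\}>0 .$$
In particular, this holds for almost every $\omega$ when $d=2$, and for every irrational $\omega$ when $d\geq3$.
\end{thm}

At weak coupling such energies occur throughout the band, and not only near its edges.

\begin{thm}\label{weak}
Let $v(y)=2\lambda\cos2\pi y$, let $\omega$ be irrational, and let $I\subset(-2,2)$ be a nonempty open interval. There is $\lambda_0=\lambda_0(I,d,\omega)>0$ such that, if $0<|\lambda|<\lambda_0$ and $\omega$ is admissible for $v$, then
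$$\mes\{E\in I\cap\Sigma:\ L(E)>0\}>0 .$$
If $d\geq3$, then $I\cap\Sigma$ also contains an interval.
\end{thm}

\begin{thm}\label{int}
Let $d\geq3$ and let $\omega$ be irrational.
\begin{itemize}
\item[(1)] $\Sigma$ contains an open interval in which $\{L>0\}$ has positive measure.
\item[(2)] For each $\delta\in(0,1)$ there is $d_0=d_0(v,\delta)$, independent of $\omega$, such that for $d\geq d_0$,
$$[\min v-2+\delta,\ \max v+2-\delta]\subset\Sigma .$$
\end{itemize}
\end{thm}

We add a few comments.
\begin{itemize}
\item[(1)] Compared with \cite{Bou00b,Bou02}, Theorem \ref{pos} passes from special frequencies to almost all of them. Compared with \cite{Kru11}, the dimension no longer depends on the coupling. On the other hand, \cite{Bou00b,Kru11} reach most energies, while we obtain a set of positive measure.
\item[(2)] Theorem \ref{int} needs neither large coupling nor a Diophantine condition, in contrast with \cite{Kru12}. Since $\Sigma\subset[\min v-2,\max v+2]$, its second part confines all gaps to small neighborhoods of the two edges.
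\item[(3)] For $d=2$ the exceptional null set of frequencies depends on $v$ and is not explicit. In that case we show that $\Sigma$ has positive measure, but not that it contains an interval.
\end{itemize}

\subsection{Notations and structure of the paper}
\begin{itemize}
\item $\langle f,g\rangle=\int_{\T^d}f\bar g\,da$. The same brackets denote the action of a distribution on a test function.
\item We set $a_d=\omega$. Thus $a_2$ is a phase if $d\geq3$, and is the frequency if $d=2$.
\item $P_\Lambda(E;a)=\det(H_\Lambda(a)-E)$, with $P_\emptyset=1$.
\item $\varphi_k(a)=e(lp_a(k))$ for $k\in\Z$, and $\chi_J=\sum_{k\in B_J}\varphi_k$. The $\varphi_k$ are orthonormal, because their frequencies $lk$ in $a_1$ are distinct. They satisfy $\varphi_k\circ T=\varphi_{k+1}$ and $\int_\T\varphi_k\,da_0=0$. Hence $F_{l,J}=2^{-J}\langle N_{B_J},\chi_J\rangle$ and $\|\chi_J\|_{L^2}\leq2^{J/2}$.
\item $\HH f(E)=\mathrm{p.v.}\int\frac{f(E')}{E-E'}dE'$ is the Hilbert transform, which is bounded on $L^2(\R)$.
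\end{itemize}

Section 2 outlines the method. Theorem \ref{conv} is proved in Section 3, Theorems \ref{pos} and \ref{weak} in Section 4, and Theorem \ref{int} in Section 5. Three elementary lemmas are collected in the appendix.

\section{Key ideas of the proof}

Our use of zeros in the phase resembles that of Cao-Shi-Zhang \cite{CSZ22}, who developed a method of Bourgain \cite{Bou00a}. They freeze the energy, reduce each block to a Schur complement on a few sites, and describe all resonances by the zeros of its determinant as a function of the phase. No eigenvalue has to be followed. In their large coupling setting there are two such zeros at each scale, and Rouch\'e's theorem locates them.

At arbitrary coupling we cannot locate the zeros, but we can still count them. The count turns out to be enough, for the following reasons.

\begin{itemize}
\item When two boxes of length about $n$ are joined through one site, the counting function gains the indicator of the event that a scalar Schur complement is negative. In the variable $a_i$ this indicator has $O(n^{i+1})$ jumps.

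\item We apply to this indicator the functional $f\mapsto\sum_k\langle f,\varphi_k\rangle$. This is one of the known invariant distributions of the skew-shift, which obstruct its cohomological equation \cite{Kat03,FF06}. The frequency of $\varphi_k$ in $a_2$ is of order $k^2$. So for $d\geq3$ only $|k|\lesssim n^{3/2}$ matter, and one junction contributes $O(n^{3/4})$. Junctions of scale $n$ have density about $1/n$, so the sum over all scales converges. For $d=2$ the variable $a_1$ alone gives the borderline bound $O(n)$, and we recover a power of $n$ by averaging in $\omega$.

\item In a gap, the counting function has bounded fluctuations in $a_0$, which forces $F_l=0$. Where $L=0$, Kotani theory bounds the fluctuations of $\log|P_\Lambda|$, which forces $\HH F_l=0$. But $\int F_l=-\hat v(l)$, and a compactly supported $L^2$ function with nonzero integral cannot be disjointly supported from its Hilbert transform.
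\end{itemize}

Detecting fluctuations of an extensive quantity through its correlation with the potential is in the spirit of Aizenman-Wehr \cite{AW90}. Here the counting of zeros replaces independence.

\section{Quantitative estimates for the counting function}

In this section $l\geq 1$ is fixed and $C$ denotes absolute constants.

\subsection{Expansion in Schur complements}

For $\Lambda\neq\emptyset$ and fixed $E,\omega$, the determinant $P_\Lambda$ is a trigonometric polynomial in $a$. Its coefficient of $e(q|\Lambda|a_0)$ has modulus $|\hat v(q)|^{|\Lambda|}\neq0$. Thus $P_\Lambda(E;a)\neq0$ for almost every $a$.

For $j\geq0$ let $\Lambda_j=(-2^j,2^j)\cap\Z$, and let $\Lambda_j^\pm$ be its positive and negative parts. The Schur complement of $H_{\Lambda_j}-E$ at the site $0$ is
\begin{equation}\label{schur}
S_j=v(a_0)-E-(H_{\Lambda_j^-}-E)^{-1}(-1,-1)-(H_{\Lambda_j^+}-E)^{-1}(1,1)
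=\frac{P_{\Lambda_j}}{P_{\Lambda_j^-}P_{\Lambda_j^+}},
\end{equation}
where the two resolvent terms are absent for $j=0$. We record its sign by
$$\xi_j=\mathbf 1\{Q_j<0\},\qquad Q_j=P_{\Lambda_j}P_{\Lambda_j^-}P_{\Lambda_j^+}.$$

\begin{lem}\label{expand}
Let $2^{j(m)}$ be the largest power of $2$ dividing $m$. For all $E,\omega$ and almost every $a$,
$$N_{B_J}(E;a)=\sum_{m\in B_J}\xi_{j(m)}(E;T^ma).$$
\end{lem}

\begin{proof}
For almost every $a$, block Gaussian elimination shows that $H_{\Lambda_j}-E$ is congruent to
$$(H_{\Lambda_j^-}-E)\oplus S_j\oplus(H_{\Lambda_j^+}-E).$$
By Sylvester's law of inertia,
\begin{equation}\label{inertia}
N_{\Lambda_j}=N_{\Lambda_j^-}+N_{\Lambda_j^+}+\xi_j .
\end{equation}
Apply this to $B_J=2^{J-1}+\Lambda_{J-1}$, then to its two halves, and so on. Each $m\in B_J$ occurs exactly once as a center, namely of the box $m+\Lambda_{j(m)}$.
\end{proof}

\subsection{Counting zeros in the phase}

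\begin{lem}\label{tail}
Let $n=2^j$, $i\in\{1,2\}$ and $R\geq1$. Fix $E$ and all variables other than $a_i$. The Fourier coefficients of $\xi_j$ as a function of $a_i$ satisfy
$$\sum_{|m|\geq R}|\widehat{\xi_j}(m)|^2\leq \frac{Cq\,n^{i+1}}R .$$
\end{lem}

\begin{proof}
The entry $v(p_a(m))$ has degree at most $q|\binom mi|\leq qn^i$ in $a_i$ for $|m|<n$. So $Q_j$ is a real trigonometric polynomial in $a_i$ of degree at most $4qn^{i+1}$. Either it vanishes identically, and then $\xi_j=0$, or it has at most $8qn^{i+1}$ zeros. In both cases $\xi_j$ is the indicator of a union of at most $8qn^{i+1}$ arcs. Now use Lemma \ref{arcs}.
\end{proof}

\subsection{The contribution of one junction}

For a finite set $\mathcal I\subset\Z$ put
$$c_k=\langle\xi_j,\varphi_k\rangle,\qquad \sigma_j(\mathcal I)=\sum_{k\in\mathcal I}c_k .$$

\begin{lem}\label{junction}
Let $n=2^j$. For every finite $\mathcal I\subset\Z$,
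\begin{equation}\label{all}
\|\sigma_j(\mathcal I)\|_*\leq C\sqrt q\,n^{5/6}.
\end{equation}
If $K\geq2$ and $\mathcal I\subset\{|k|\geq K\}$, then
\begin{equation}\label{far}
\|\sigma_j(\mathcal I)\|_*\leq C\sqrt q\,n^{3/2}K^{-1/4}.
\end{equation}
In particular, the series $\sigma_j(\Z)$ converges in $\|\cdot\|_*$, and both bounds extend to infinite sets $\mathcal I$.
\end{lem}

\begin{proof}
By the inequalities of Bessel and Cauchy-Schwarz,
\begin{equation}\label{near}
\sum_{|k|<K}|c_k|\leq(3K)^{1/2}\qquad(K\geq2).
\end{equation}
For the remaining indices we treat the two cases separately.

\smallskip
\textbf{Case 1: $d\geq3$.} If $|k|\geq K\geq2$, the frequency of $\varphi_k$ in $a_2$ is $l\binom k2\geq K^2/4$. We apply Lemma \ref{tail} with $i=2$ and integrate over the other phases. This gives
$$\sum_{|k|\geq K}|c_k|^2\leq Cqn^3K^{-2}.$$
By Cauchy-Schwarz on each block $2^sK\leq|k|<2^{s+1}K$, $s\geq0$,
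$$\sum_{|k|\geq K}|c_k|\leq C\sqrt q\,n^{3/2}K^{-1/2}.$$
This implies \eqref{far}. Together with \eqref{near} for $K=2n^{3/2}$, it gives \eqref{all}, even with the exponent $3/4$.

\smallskip
\textbf{Case 2: $d=2$.} Fix $E$, and let $\|\cdot\|$ be the norm of $L^2(d\omega)$. Write
$$c_k(\omega)=b_k(\omega)\,e\Big(-l\binom k2\omega\Big),\qquad
b_k(\omega)=\int_{\T^2}\xi_j\,e(-la_0-lka_1)\,da .$$
Split $b_k=b_k'+b_k''$, where $b_k'$ contains the frequencies in $\omega$ of modulus at most $R$. Lemma \ref{tail} with $i=1$ and with $i=2$, and Parseval's identity on $\T^3$, give
$$\sum_{|k|\geq K}\|b_k\|^2\leq\frac{Cqn^2}K,\qquad \sum_k\|b_k''\|^2\leq\frac{Cqn^3}R .$$

Suppose first that $\mathcal I\subset\{K\leq|k|<2K\}$, and let $R\geq K$. For indices of the same sign in this range, the integers $l\binom k2$ are at least $K$ apart. So each frequency lies in the Fourier support of at most $6R/K$ of the functions $b_k'(\omega)e(-l\binom k2\omega)$. We use this almost orthogonality for the $b_k'$, and Cauchy-Schwarz for the $b_k''$:
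$$\|\sigma_j(\mathcal I)\|^2\leq C\,\frac RK\cdot\frac{qn^2}K+CK\cdot\frac{qn^3}R .$$
The choice $R=K^{3/2}n^{1/2}$ yields
$$\|\sigma_j(\mathcal I)\|\leq C\sqrt q\,n^{5/4}K^{-1/4}.$$
Summing over dyadic blocks extends this bound to all finite $\mathcal I\subset\{|k|\geq K\}$, which implies \eqref{far}. Together with \eqref{near} for $K=2n^{5/3}$, it gives \eqref{all}.
\end{proof}

\subsection{Proof of Theorem \ref{conv}}

Define
$$F_l=\sum_{j\geq0}2^{-j-1}\sigma_j(\Z).$$
The series converges by \eqref{all}. Since $\langle\xi_j\circ T^m,\varphi_k\rangle=\langle\xi_j,\varphi_{k-m}\rangle$, Lemma \ref{expand} gives
$$F_{l,J}=2^{-J}\sum_{m\in B_J}\sigma_{j(m)}(B_J-m).$$
For $j<J$, exactly $2^{J-j-1}$ sites $m\in B_J$ have $j(m)=j$.

Let $J_1=\lfloor J/20\rfloor$ and $K=2^{J/2}$. By \eqref{all}, the terms with $j>J_1$ contribute at most $C\sqrt q\,2^{-J_1/6}$ to either $F_l$ or $F_{l,J}$. The remaining part of $F_l-F_{l,J}$ equals
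$$2^{-J}\sum_{m\in B_J,\ j(m)\leq J_1}\sigma_{j(m)}\big(\Z\setminus(B_J-m)\big).$$

If $K\leq m\leq2^J-K$, then $\Z\setminus(B_J-m)\subset\{|k|\geq K\}$. By \eqref{far}, these sites contribute at most
$$C\sqrt q\,2^{3J_1/2}K^{-1/4}\leq C\sqrt q\,2^{-J/20}.$$
There are at most $2K$ other sites. By \eqref{all}, they contribute at most $C\sqrt q\,K2^{-J}2^{5J_1/6}$. Each of the three bounds is at most $C\sqrt q\,2^{-J/120}$.

Finally, fix $E_0$. For almost every $a$ we have $P_{B_J}(E_0;a)\neq0$, so $N_{B_J}(\cdot\,;a)$ is constant near $E_0$. By dominated convergence $F_{l,J}$ is continuous. For $d\geq3$, so is its uniform limit $F_l$. \qed

\section{Positivity of the Lyapunov exponent}

From now on $\omega$ is admissible, and $F_l\in L^2(\R)$ is the limit of $F_{l,J}$.

\subsection{Where $F_l$ and its Hilbert transform vanish}

\begin{lem}\label{gap}
If $E\notin\Sigma$, then $F_{l,J}(E)\to0$. Hence $F_l=0$ almost everywhere outside $\Sigma$, and everywhere outside $\Sigma$ if $d\geq3$.
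\end{lem}

\begin{proof}
Let $g=\operatorname{dist}(E,\Sigma)$. We claim that $H_\Lambda(a)$ has at most two eigenvalues in $(E-g,E+g)$. Otherwise some nonzero combination $\psi$ of three eigenvectors vanishes at both ends of $\Lambda$. Extended by zero, it satisfies
$$\|(H(a)-E)\psi\|=\|(H_\Lambda(a)-E)\psi\|<g\|\psi\|,$$
which is impossible.

Changing $a_0$ by $t$ changes $H_\Lambda(a)$ by at most $|t|\max|v'|$ in norm. If this is less than $g$, then $N_\Lambda(E;a)$ changes by at most $2$. So the oscillation of $N_\Lambda(E;a)$ in $a_0$ is bounded by a constant $C_E$, independent of $\Lambda$ and of the other phases.

The average of $N_{B_J}$ over $a_0$ is orthogonal to $\chi_J$. Subtracting it, we find $|F_{l,J}(E)|\leq C_E2^{-J/2}$.
\end{proof}

We use the following result of Kotani theory \cite{Kot84,Sim83,DS83}; see also \cite{Dam07}. \emph{For Lebesgue almost every $E$ with $L(E)=0$, there is a measurable map $B:\T^d\to SL(2,\R)$ such that $\int\|B\|^2da<\infty$ and $B(Ta)A(a)B(a)^{-1}\in SO(2)$ for almost every $a$.} For such $E$, Cauchy-Schwarz gives
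\begin{equation}\label{kotani}
\kappa(E):=\sup_n\int_{\T^d}\|A_n(E;a)\|\,da<\infty .
\end{equation}

\begin{lem}\label{zero}
$\HH F_l(E)=0$ for almost every $E\in[-M,M]$ with $L(E)=0$.
\end{lem}

\begin{proof}
Write $P_n=P_{[1,n]}$, $N_n=N_{[1,n]}$ and $\widetilde N_n=N_n-n\mathbf 1_{\{E>0\}}$. The last function is supported in $[-M,M]$. Computing with one eigenvalue at a time, we get
\begin{equation}\label{thouless}
\HH\widetilde N_n=\log|P_n|-n\log|E|,\qquad \int\widetilde N_n\,dE=-\tr H_{[1,n]}.
\end{equation}
Functions that do not depend on $a$ are orthogonal to $\chi_J$. Therefore, with $n=2^J-1$ and for almost every $E$,
\begin{equation}\label{HFJ}
\HH F_{l,J}(E)=2^{-J}\langle\log|P_n|,\chi_J\rangle,\qquad
|\HH F_{l,J}(E)|^2\leq2^{-J}\int_{\T^d}\log^2|P_n|\,da .
\end{equation}

Up to signs, $(P_n,P_{n-1})$ is the first column of $A_n$. Its length lies between $\|A_n\|^{-1}$ and $\|A_n\|$. Hence
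$$\big|\log|P_n|\big|\leq\log\|A_n\|+1+\big|\log|P_n/P_{n-1}|\big| .$$
By interlacing, $|\widetilde N_n-\widetilde N_{n-1}|\leq1$. So \eqref{thouless} shows that $\log|P_n/P_{n-1}|$ is bounded in $L^2([-M,M],dE)$, uniformly in $n$ and $a$. Also $\log^2x\leq4x$ for $x\geq1$.

Let $Z_R=\{E\in[-M,M]:\ \kappa(E)\leq R\}$. The preceding bounds give
$$\sup_n\int_{Z_R}\int_{\T^d}\log^2|P_n|\,da\,dE<\infty .$$
By \eqref{HFJ}, $\HH F_{l,J}\to0$ in $L^2(Z_R)$. Since $\HH F_{l,J}\to\HH F_l$ in $L^2(\R)$, we have $\HH F_l=0$ almost everywhere on $Z_R$. Now let $R\to\infty$ and use \eqref{kotani}.
\end{proof}

\subsection{Proof of Theorem \ref{pos}}

Choose $l\geq1$ with $\hat v(l)\neq0$. We have $\langle v(p_a(m)),\varphi_k\rangle=\hat v(l)\delta_{m,k}$. So \eqref{thouless} gives $\int F_{l,J}\,dE=-(1-2^{-J})\hat v(l)$, and hence $\int F_l\,dE=-\hat v(l)$.

Apply Lemma \ref{bilinear} with $\zeta(E)=E$ and $f_1=f_2=F_l$:
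\begin{equation}\label{identity}
2\int E\,F_l(E)\,\HH F_l(E)\,dE=\hat v(l)^2\neq0 .
\end{equation}
Thus $F_l\cdot\HH F_l\neq0$ on a set of positive measure. Almost every point of this set lies in $\Sigma$ by Lemma \ref{gap}, and has $L>0$ by Lemma \ref{zero}. \qed

\subsection{Weak coupling}

Let $v=2\lambda\cos2\pi y$ with $0<|\lambda|\leq1$, so that $F_1$ and $F_2$ are supported in $[-4,4]$. Limits $\lambda\to0$ are taken along values for which the fixed frequency $\omega$ is admissible. Let $\rho(E)=\pi^{-1}(4-E^2)^{-1/2}\mathbf 1_{\{|E|<2\}}$ be the free density of states.

\begin{lem}\label{limit}
As $\lambda\to0$, in the sense of distributions,
$$\lambda^{-1}F_1\to-\rho,\qquad \lambda^{-2}F_2\to u,$$
where $\HH u$ does not vanish on any open subinterval of $(-2,2)$.
\end{lem}

\begin{proof}
\textbf{Step 1: existence of the limits.} Let $l\in\{1,2\}$ and $D_lf=\sum_k\langle f,\varphi_k\rangle$. Let $g$ be a polynomial of degree $m\geq1$, and let $\|g\|_\infty$ be its maximum modulus on $[-4,4]$. The function $g(H(a))(0,0)$ has degree at most $m^2$ in $a_1$. So only $|k|\leq m^2$ contribute to
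$$\Phi_l(g,\lambda)=D_l\big(g(H)(0,0)\big),$$
and Bessel's inequality gives $|\Phi_l(g,\lambda)|\leq2m\|g\|_\infty$ for $\lambda\in[-1,1]$.

We have
$$\int_{-4}^4g'N_\Lambda\,dE=|\Lambda|g(4)-\tr g(H_\Lambda).$$
Moreover, $g(H_\Lambda(a))(i,i)=g(H(T^ia))(0,0)$ for all but at most $2m$ sites $i\in\Lambda$. Taking $\Lambda=B_J$, pairing with $2^{-J}\chi_J$ and letting $J\to\infty$, we obtain
$$\int g'F_l\,dE=-\Phi_l(g,\lambda).$$

The function $\Phi_l$ is a polynomial in $\lambda$ of degree at most $m$. It is divisible by $\lambda^l$, because the coefficient of $\lambda^r$ in $g(H)(0,0)$ has degree at most $r$ in $a_0$. Markov's inequality for derivatives of polynomials therefore gives
$$|\lambda^{-l}\Phi_l(g,\lambda)|\leq2m^5\|g\|_\infty .$$
A smooth function on $[-4,4]$ has a Chebyshev expansion with rapidly decreasing coefficients. Hence $\lambda^{-l}F_l$ converges to a distribution $u_l$ supported in $[-4,4]$. For polynomial $g$, the number $-\langle u_l,g'\rangle$ is the coefficient of $\lambda^l$ in $\Phi_l(g,\lambda)$.

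\smallskip
\textbf{Step 2: computation of the limits.} Let $V_i=2\cos2\pi p_a(i)$ and $\gamma_h=D_2(V_0V_h)$. By shift invariance, $D_1(V_i)=1$ and $D_2(V_iV_{i+h})=\gamma_h$. For $g=E^m$, the coefficient of $\lambda$ in $\Phi_1$ and that of $\lambda^2$ in $\Phi_2$ are thus
$$m\Delta^{m-1}(0,0)\qquad\text{and}\qquad\frac m2\sum_h\gamma_h\sum_{s+s'=m-2}\Delta^s(0,h)\Delta^{s'}(0,h).$$
The first formula says that $u_1=-\rho$.

Put $u=u_2$. We sum the second formula over the Taylor series of $g=\log(1-E/z)$, for $|z|>4$. This gives
\begin{equation}\label{cauchy}
\Big\langle u,\frac1{\cdot-z}\Big\rangle=\frac12\sum_h\gamma_h\big[(\Delta-z)^{-1}(0,h)\big]^2
=\frac{\sum_h\gamma_hw^{2|h|}}{2(w-w^{-1})^2},
\end{equation}
where $z=w+w^{-1}$ and $|w|<1$.

To find $\gamma_h$, note that only the term $e(p_a(0)+p_a(h))$ of $V_0V_h$ has frequency $2$ in $a_0$. Comparing frequencies in $a_1$ with those of $e(2p_a(k))$ forces $h=2k$. Also $\binom{2k}2-2\binom k2=k^2$. Hence
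$$\gamma_h=\delta_{h,0}\quad(d\geq3),\qquad\quad
\gamma_{2k}=e(k^2\omega),\quad \gamma_{2k+1}=0\quad(d=2).$$
In particular $\gamma_h$ is bounded and even, and \eqref{cauchy} extends to all non-real $z$.

\smallskip
\textbf{Step 3: non-vanishing.} The distribution $-\HH u$ is the mean of the two boundary values of \eqref{cauchy}. On $(-2,2)$, with $E=2\cos\vartheta$, this gives
$$\HH u=\frac1{8\sin^2\vartheta}\sum_h\gamma_he^{2ih\vartheta}.$$
For $d\geq3$ the sum equals $1$. For $d=2$ it equals $\Theta(2\vartheta/\pi)$, where $\Theta(t)=\sum_ke(k^2\omega+kt)$ is a nonzero distribution on $\T$. Since
$$\Theta(t+2\omega)=e(-\omega-t)\Theta(t),$$
the support of $\Theta$ is invariant under an irrational rotation. So it is all of $\T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
By Lemma \ref{limit}, there is $\zeta\in C_c^\infty(I)$ with $\langle\HH u,\zeta\rho\rangle\neq0$. The kernel
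$$\Xi(E,E')=\frac{\zeta(E)-\zeta(E')}{E-E'}$$
is smooth. The tensor product is sequentially continuous on distributions with supports in a fixed compact set. So Lemmas \ref{bilinear} and \ref{limit} give
$$\lambda^{-3}\int\zeta\,(F_1\HH F_2+F_2\HH F_1)\,dE\ \longrightarrow\ -\langle\rho\otimes u,\Xi\rangle .$$
Since $\HH\rho=0$ on $(-2,2)$, we have $\int\Xi(E,\cdot)\rho(E)\,dE=-\HH(\zeta\rho)$. Thus the limit equals
$$\langle u,\HH(\zeta\rho)\rangle=-\langle\HH u,\zeta\rho\rangle\neq0 .$$

For small $\lambda$ it follows that $F_1\HH F_2+F_2\HH F_1\neq0$ on a subset of $I$ of positive measure. By Lemmas \ref{gap} and \ref{zero}, almost every point of this subset lies in $\Sigma\cap\{L>0\}$. If $d\geq3$, then $I\cap(\{F_1\neq0\}\cup\{F_2\neq0\})$ is a nonempty open set, and it is contained in $\Sigma$ by Lemma \ref{gap}.
\end{proof}

\section{Intervals in the spectrum}

\begin{proof}[Proof of Theorem \ref{int}]
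(1) Take $l$ as in \eqref{identity}. The set $\{F_l\neq0\}$ is open by Theorem \ref{conv}, and it is contained in $\Sigma$ by Lemma \ref{gap}. By \eqref{identity}, one of its components meets $\{\HH F_l\neq0\}$ in positive measure. Now apply Lemma \ref{zero}.

\smallskip
(2) Write $\alpha=\min v$, $\beta=\max v$ and $V_k=v(p_a(k))$. Fix $E\in[\alpha-2+\delta,\beta+2-\delta]$. Define
$$G_J(E)=-2^{-J}\sum_{k\in B_J}\int N_{B_J}\,(V_k-\hat v(0))\,da
=-2\operatorname{Re}\sum_{l=1}^q\overline{\hat v(l)}\,F_{l,J}(E).$$
By Theorem \ref{conv} and Lemma \ref{gap},
\begin{equation}\label{crit}
E\notin\Sigma\quad\Longrightarrow\quad|G_J(E)|\leq C_v2^{-J/120}\ \text{ for all }J\geq2,
\end{equation}
where $C_v$ depends only on $v$. We bound $G_J(E)$ from below when $d\geq2^J$.

The map $a\mapsto(p_a(0),\dots,p_a(d-1))$ is an automorphism of $\T^d$, because its matrix is unitriangular. So the $V_k$, $k\in B_J$, are independent and identically distributed.

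Let $r_k^\pm$ be the diagonal entries at $k\pm1$ of the resolvents of the parts of $B_J$ to the right and to the left of $k$. We set $r_k^\pm=0$ if that part is empty. As in \eqref{schur} and \eqref{inertia}, $N_{B_J}$ is almost surely the sum of
$$\mathbf 1\{V_k<E+r_k^-+r_k^+\}$$
and a function independent of $V_k$. Therefore
$$G_J(E)=2^{-J}\sum_{k\in B_J}\int h(E+r_k^-+r_k^+)\,da,\qquad
h(s)=-\int_{\{v<s\}}(v(y)-\hat v(0))\,dy .$$
The function $h$ is continuous and nonnegative, and it is positive on $(\alpha,\beta)$.

Let $t=\frac12\big(\frac{\alpha+\beta}2-E\big)$, and take $R$ and $c$ from Lemma \ref{steer}. Suppose that $B_J$ has at least $R$ sites on each side of $k$. Then $r_k^+$ is obtained by applying the maps $r\mapsto(V_i-E-r)^{-1}$, for $i=k+R,\dots,k+1$, to a value that is independent of these $V_i$. The same holds for $r_k^-$, and the two sides are independent.

So with probability at least $c^2$ we have $|r_k^\pm-t|\leq(\beta-\alpha)/8$ for both signs. On this event, $E+r_k^-+r_k^+$ lies in the middle half of $[\alpha,\beta]$. Hence there is $c_1=c_1(v,\delta)>0$ such that
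$$G_J(E)\geq c_1\qquad\text{whenever }4R+2\leq2^J\leq d .$$
Fix $J\geq 2$ with $2^J\geq4R+2$ and $C_v2^{-J/120}<c_1$, and put $d_0=2^J$. For $d\geq d_0$, \eqref{crit} shows that $E\in\Sigma$.
\end{proof}

\appendix

\section{}

\begin{lem}\label{arcs}
If $f$ is the indicator of a union of at most $m_0$ arcs of $\T$, then $\sum_{|m|\geq R}|\hat f(m)|^2\leq m_0/R$ for all $R\geq1$.
\end{lem}

\begin{proof}
For $h>0$,
$$\sum_m|e(mh)-1|^2|\hat f(m)|^2=\int_\T|f(t+h)-f(t)|^2dt\leq2m_0h .$$
Average over $h\in[0,1/R]$. For $|m|\geq R$, the average of $|e(mh)-1|^2$ is at least $2-1/\pi>1$.
\end{proof}

\section{}

\begin{lem}\label{bilinear}
Let $f_1,f_2\in L^2(\R)$ have compact support, and let $\zeta$ be smooth. Then
$$\int\zeta\,(f_1\HH f_2+f_2\HH f_1)\,dE=\iint\frac{\zeta(E)-\zeta(E')}{E-E'}f_1(E)f_2(E')\,dE\,dE' .$$
\end{lem}

\begin{proof}
Restrict the kernel of $\HH$ and the double integral to $|E-E'|>\varepsilon$. The identity then follows from Fubini's theorem. As $\varepsilon\to0$, the truncated Hilbert transforms converge in $L^2$, and the right side converges because its kernel is locally bounded.
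\end{proof}

\section{}

\begin{lem}\label{steer}
Let $\alpha=\min v$, $\beta=\max v$ and $\delta\in(0,1)$. Let $V_1,V_2,\dots$ be independent, each distributed as $v(y)$ with $y$ uniform on $\T$. There are $R\in\mathbb N$ and $c>0$, depending only on $v$ and $\delta$, with the following property. Let $E\in[\alpha-2+\delta,\beta+2-\delta]$ and $t=\frac12(\frac{\alpha+\beta}2-E)$. For any $r_0\in\R\cup\{\infty\}$, the sequence $r_i=(V_i-E-r_{i-1})^{-1}$ satisfies
$$\mathbb P\big(|r_R-t|\leq(\beta-\alpha)/8\big)\geq c .$$
\end{lem}

\begin{proof}
The values $w\in[\alpha,\beta]$ with $|w-E|\leq2-\delta/2$ form an interval of length at least $2\delta_1$, where $\delta_1=\frac12\min(\delta/2,\beta-\alpha)$. Write $w-E=2\cos\vartheta$. Then $\vartheta$ ranges over a subinterval of $(0,\pi)$ of length at least $\delta_1$.

In the coordinate $s\in\R/\pi\Z$ given by $r=\sin s/\sin(s+\vartheta)$, the map $r\mapsto(w-E-r)^{-1}$ becomes $s\mapsto s+\vartheta$. For fixed $r$, the coordinate $s(r,\vartheta)\in[0,\pi)$ is continuous in $\vartheta$. If $R\delta_1\geq3\pi$, the intermediate value theorem gives $\vartheta$ such that
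$$s(r_0,\vartheta)+R\vartheta-s(t,\vartheta)\in\pi\Z .$$
For the corresponding $w$, the choice $V_1=\dots=V_R=w$ leads to $r_R=t$.

As a point of $\R\cup\{\infty\}$, $r_R$ depends continuously on $(E,r_0,V_1,\dots,V_R)$, and these variables range over a compact set. Also $t$ is bounded. So there is $\varepsilon=\varepsilon(v,\delta)>0$ such that $|r_R-t|\leq(\beta-\alpha)/8$ whenever all $|V_i-w|\leq\varepsilon$. This event has probability at least $\min(1,\varepsilon/\max|v'|)^R$.
\end{proof}

\end{document}
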